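\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
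\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Line bundles of surface singularities in $\C^3$]
{Principal cycles and line bundles of surface singularities in $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the following for every normal surface singularity in $\C^3$
whose link is a rational homology sphere:
(1) some divisorial valuation has a finitely generated graded ring, so
the singularity degenerates to a cone over a rational cuspidal curve;
(2) the Poincar\'e series of this valuation satisfies a
Campillo--Delgado--Gusein-Zade type inequality;
(3) the conjectural Seiberg--Witten bound of N\'emethi and Nicolaescu,
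which can fail for a single spin$^c$ structure, holds for all line
bundles after summation over the spin$^c$ structures;
(4) in particular, the Casson--Walker invariant gives a sharp bound for
the geometric genus of the universal abelian cover.

No nondegeneracy condition is imposed on the equation. For the finite
generation in (1) it is enough that the resolution graph is a tree.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,o)$ be a normal surface singularity whose link $M$ is a rational
homology sphere. N\'emethi and Nicolaescu \cite{NN} conjectured that its
geometric genus is at most a normalized Seiberg--Witten invariant of $M$,
with equality in the $\Q$-Gorenstein case. This generalizes the Casson
Invariant Conjecture of Neumann and Wahl \cite{NW}, and it was extended
in \cite{Line} to all line bundles and all spin$^c$ structures. For
splice-quotients the predicted identities were proved in \cite{BN,N}.
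In \cite{N}, which is our starting point, N\'emethi also recovers their
Poincar\'e series and their principal cycles from the graph. The
inequality for the geometric genus is known as well for almost rational
graphs \cite{NOSZ}, for suspensions of irreducible plane curves
\cite{NN3} and for Newton nondegenerate hypersurfaces \cite{Sig}. In
general it is false, and the counterexamples of Luengo,
Melle-Hern\'andez and N\'emethi \cite{LMN} are hypersurfaces.

This article establishes two parts of the theory of splice-quotients, in
a suitable form, for \emph{all} hypersurfaces with rational homology
sphere link.

The first concerns functions. The theory in \cite{N} rests on the end
curve condition, which supplies functions with prescribed divisors. A
hypersurface need not satisfy this condition. We show that it always has
a resolution with a vertex, called a \emph{root}, such that the zero
curve of some function meets only the corresponding exceptional curve,
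cf.\ (\ref{th:root}). The valuation of a root has a finitely generated
graded ring. The examples of \cite{LMN} are built from rational cuspidal
plane curves, and we obtain a converse: every hypersurface singularity
with rational homology sphere link degenerates to a weighted cone over a
rational cuspidal curve, not necessarily planar. For rational
singularities every divisorial valuation is finitely generated
\cite{Go}, whereas a general normal surface singularity may have no such
valuation \cite{Cut}. The latter happens even for integral homology
sphere links, cf.\ (\ref{ex:noroot}).

The second concerns cohomology. We prove that the conjectured
inequalities become true when they are added up over all spin$^c$
structures, cf.\ (\ref{th:main}). This holds for arbitrary line bundles,
natural or not. On the topological side the sum is a multiple of the
Casson--Walker invariant. For the trivial bundle, the analytic side
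computes the geometric genus of the universal abelian cover. The bound
is attained by every splice-quotient.

The last section proves the key lemma, which is the only place where the
embedding in $\C^3$ is used. It says that one of the two sides of each
edge of the graph carries a function without non-exceptional zeros. The
second result holds for any singularity with rational homology sphere
link that has a root. We do not know whether it holds without a root.

\section{Notations and motivations}

\subsection{General surface singularities}\label{ss:not}
Let $\pi:\tX\to X$ be a good resolution of a complex normal surface
singularity $(X,o)$, with exceptional curve $E=\bigcup_{v\in\cV}E_v$ and
dual graph $\Gamma$. The valency of $v$ is $\delta_v$. Neighbourhoods of
compact curves are shrunk whenever necessary.

Write $L$ for the lattice of integral cycles and $L'\subset L\otimes\Q$
for its dual, and put $H=L'/L$. The basis $\{E_v^*\}$ of $L'$ is given by
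$(E_v^*,E_v)=-1$ and $(E_v^*,E_u)=0$ for $u\ne v$. The $E_v$-coefficient
of $l'\in L'$ is $l'_v$. The $E_v$-coefficient of $E_u^*$ is
\[
m_{uv}:=-(E_u^*,E_v^*)>0.
\]
Hence all elements of the anti-nef cone $\cS'=\sum_v\Z_{\ge0}E_v^*$ are
effective. For $h\in H$, let $r_h$ be its representative with
coefficients in $[0,1)$. The canonical class is $K\in L'$.

The link $M$ is a rational homology sphere exactly when $\Gamma$ is a
tree of rational curves. Assume this in the rest of (\ref{ss:not}). Then
$\Pic(\tX)$ is an extension of $L'$ by $H^1(\cO_{\tX})$, so it has no
torsion. The map $l\mapsto\cO(l)$ extends uniquely to a homomorphism
$L'\to\Pic(\tX)$ with $c_1(\cO(l'))=l'$. Its values are the
\emph{natural} line bundles. We write $\cL(l')=\cL\otimes\cO(l')$. The
universal abelian cover $(Y,o)$ of $(X,o)$ satisfies \cite{Line}
\begin{equation}\label{eq:uac}
p_g(Y,o)=\sum_{h\in H}h^1(\cO(-r_h)).
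\end{equation}
We use the vanishing theorem \cite[(3.2)]{Laufer} in the form
\begin{equation}\label{eq:van}
H^1(\tX,\cL)=0\quad\text{if }-c_1(\cL)\in-K+\cS'.
\end{equation}
The Casson--Walker invariant is normalized by
\begin{equation}\label{eq:cw}
-24\,\lambda(M)=\sum_uE_u^2+3|\cV|+\sum_u(\delta_u-2)m_{uu}.
\end{equation}
It is denoted by $\lambda/|H|$ in \cite{NN,BN}, and it is the Casson
invariant if $H=0$. With the sign convention of \cite{BN,N}, the
Seiberg--Witten invariants satisfy \cite[\S3]{BN}
\begin{equation}\label{eq:sumsw}
\sum_{\sigma\in\mathrm{Spin}^c(M)}\sw_\sigma=|H|\,\lambda(M).
\end{equation}

\subsection{First motivation: the Seiberg--Witten bound}\label{ss:sw}
Let $M$ be a rational homology sphere. For $\cL\in\Pic(\tX)$ consider the
following normalization of Wahl's local Euler characteristic \cite{Wahl}:
\begin{equation}\label{eq:g}
\fg(\cL):=\dim\frac{H^0(\tX\setminus E,\cL)}{H^0(\tX,\cL)}+h^1(\cL)
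+\frac{(K-2c_1(\cL))^2+|\cV|}{8}.
\end{equation}
Replacing $\cL$ by $\cL(-l)$, with $l\in L$ effective, adds
$\chi(\cL|_l)$ to the sum of the first two terms. By Riemann--Roch it
subtracts the same number from the third. Thus $\fg$ is a function on
$\Pic(\tX)/L$; up to sign it is the constant of \cite[\S3]{N}. It is also
unchanged under pullback by a blow-up.

A nonzero section of $\cL$ on $\tX\setminus E$ is meromorphic along $E$.
The exceptional part $l$ of its divisor satisfies $l-c_1(\cL)\in\cS'$, so
\begin{equation}\label{eq:low}
l\ge c_1(\cL).
\end{equation}
In particular the first term of (\ref{eq:g}) vanishes if
$c_1(\cL)=-r_h$. The inequality conjectured in \cite{NN,Line} therefore
reads
\begin{equation}\label{eq:conj}
\fg(\cL)\le-\sw_{[c_1(\cL)]*\sigma_{\mathrm{can}}},
\end{equation}
where $\sigma_{\mathrm{can}}$ is the canonical spin$^c$ structure. Since
it fails for some hypersurfaces, we ask whether its mean over the
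spin$^c$ structures is true. By (\ref{eq:sumsw}) this means: \emph{is the
number}
\[
\bar\fg(\cL):=\frac1{|H|}\sum_{h\in H}\fg(\cL(-r_h))
\]
\emph{at most $-\lambda(M)$?}

\subsection{Second motivation: principal cycles}
For a splice-quotient, every element of $\cS'$ has a multiple which is
the exceptional part of the divisor of a function \cite[\S5]{N}.
Moreover, natural line bundles stay natural on the subgraphs used in the
inductive proofs. The next definition asks for this kind of behaviour at
one vertex only. It makes sense for any link.

\begin{definition}\label{def:root}
A connected union $\Sigma\ne E$ of components of $E$ is \emph{principal}
if some neighbourhood $U$ of $\Sigma$ carries a holomorphic function with
zero set $E\cap U$. The \emph{branches} of a vertex $v$ are the connected
components of $\bigcup_{u\ne v}E_u$. We call $v$ a \emph{root} if all its
branches are principal.
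\end{definition}

The second question is: \emph{which singularities have a root in some
resolution?}

\subsection{Third motivation: the Campillo--Delgado--Gusein-Zade
identity}\label{ss:cdg}
Let $M$ be a rational homology sphere. Fix a vertex $v$ and a line bundle
$\cL$ with $c_1(\cL)=0$. Put $\Lambda=L'/\bigoplus_{u\ne v}\Z E_u$. If
$\gamma\in\Lambda$ is represented by $l'$, set $\gamma_v=l'_v$ and
\[
\cF(\gamma)=H^0\Big(\tX\setminus\bigcup_{u\ne v}E_u,\ \cL(-l')\Big),
\qquad
\fp(\gamma)=\dim\cF(\gamma)/\cF(\gamma+E_v).
\]
By (\ref{eq:low}), $\fp(\gamma)=0$ for $\gamma_v<0$. Define
\[
\cP_v(t)=\sum_{\gamma\in\Lambda}\fp(\gamma)\,t^{\gamma_v},
\qquad
Z_v(t)=\prod_{u\in\cV}(1-t^{m_{uv}})^{\delta_u-2}.
\]
For trivial $\cL$, the first is the Poincar\'e series of the
$E_v$-divisorial filtration of $\cO_{Y,o}$. For splice-quotients it
equals $Z_v$; this is the one-variable form of the identity of \cite{CDG},
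as generalized in \cite[\S4]{N}. The third question is: \emph{how do the
two series compare when they differ?}

We compare them at $t=1$. Suppose that $A(e^{-s})$ is meromorphic at
$s=0$, with expansion $a_0s^k(1+a_1s+a_2s^2+\cdots)$ and $a_0\ne0$. Put
\[
\kappa(A):=a_2-a_1^2/2 .
\]
This is the coefficient of $s^2$ in the logarithm of the bracket. Hence
\begin{equation}\label{eq:kappa}
\begin{gathered}
\kappa(AB)=\kappa(A)+\kappa(B),\qquad \kappa(A(t^a))=a^2\kappa(A),\\
\kappa(t^a)=0,\qquad \kappa(1-t^a)=a^2/24 .
\end{gathered}
\end{equation}

\section{General results}

\subsection{}\label{ss:gen}
Fix a vertex $v$ and put $m=m_{vv}$. Let $E^i$ be the branches of $v$,
and let $\tX_i$ be small strictly pseudoconvex neighbourhoods of them.
Each $\tX_i$ resolves a normal singularity, whose invariants we denote by
$\Gamma_i$, $L_i'$, $H_i$, $M_i$, and so on. Write $\cL_i=\cL|_{\tX_i}$,
and let $R_i:L'\to L_i'$ be the restriction.

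If $\Gamma$ is a tree, then $C_i=E_v\cap\tX_i$ is a disc. It meets $E^i$
transversally at a point $P_i$ of one component $E_{w_i}$. In $L\otimes\Q$
one has the orthogonal decomposition
\begin{equation}\label{eq:orth}
l'=\frac{l'_v}{m}E_v^*+\sum_iR_il' .
\end{equation}

\begin{proposition}\label{pr:gen}
Assume that $\Gamma$ is a tree and that $v$ is a root.
\begin{enumerate}
\item For some $a>0$, the sheaf $\cO(-aE_v^*)$ is generated by an ideal
of $\cO_{X,o}$. The graded ring $\Gr_v\cO_{X,o}$ of the valuation
$\ord_{E_v}$ is a finitely generated domain, and its $\Proj$ is a
bijective image of $E_v$.
\item Each $w_i$ is a root of $\tX_i$.
\end{enumerate}
Assume moreover that $M$ is a rational homology sphere.
\begin{enumerate}\setcounter{enumi}{2}
\item The restriction of $\cO(l')$ to $\tX_i$ is $\cO(R_il')$. In
particular $\cO(-E_v^*)$ is trivial there, and
$\cO_{\tX_i}(C_i)=\cO_{\tX_i}(-E_{w_i}^*)$, the dual being taken in
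$\Gamma_i$.
\item If $c_1(\cL)=0$, then $\kappa(\cP_v)$ is defined, and
\begin{equation}\label{eq:rec}
\bar\fg(\cL)+\lambda(M)=\sum_i\big(\bar\fg(\cL_i)+\lambda(M_i)\big)
+\frac{\kappa(\cP_v)-\kappa(Z_v)}{m}.
\end{equation}
\end{enumerate}
\end{proposition}

Formula (\ref{eq:rec}) is an averaged form of the surgery formulas of
Okuma \cite{Ok} and of Braun and N\'emethi \cite{BN}. We give a direct
proof, since we need it for arbitrary $\cL$.

\subsection{Proof of Proposition (\ref{pr:gen})}\label{ss:prgen}
Take a function on $\tX_i$ with zero set $E^i\cup C_i$. Its divisor is
orthogonal to the components of $E^i$, so it is a positive multiple of
the restriction of $E_v^*$. Hence $\cO(-aE_v^*)$ is trivial on every
$\tX_i$ when $a$ is sufficiently divisible.

Let $X_v$ be the normal surface obtained by contracting the branches, and
let $\bar E_v$ be the image of $E_v$. By the above, $-\bar E_v$ is
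$\Q$-Cartier. It has positive degree on the only exceptional curve of
$X_v\to X$, so it is relatively ample. Thus a multiple of it is globally
generated, and the Rees algebra $\bigoplus_nH^0(X_v,\cO(-n\bar E_v))$ of
the valuation is finitely generated, with $\Proj$ equal to $X_v$. Its
quotient $\Gr_v\cO_{X,o}$ defines the curve $\bar E_v$. Each branch meets
$E_v$ once, so $E_v\to\bar E_v$ is bijective. This proves (1).

For (2), restrict the same function to neighbourhoods of the branches of
$w_i$ in $\Gamma_i$. For (3), note that a multiple of any $l'$ is an
integral combination of $aE_v^*$ and of the $E_u$ with $u\ne v$. The
statement holds for these cycles, and $\Pic(\tX_i)$ has no torsion.

We turn to (4). Call $l'\in L'$ \emph{deep} if $l'$, $l'+E_v$ and
$l'-E_v^*$ lie in $-K+\cS'$. The maps $R_i$ induce an isomorphism
\begin{equation}\label{eq:T}
\Lambda/\Z E_v^*\simeq\prod_iH_i .
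\end{equation}
This group is finite, each of its elements has a deep representative, and
adding $E_v^*$ preserves deepness. Therefore every $\gamma\in\Lambda$ with
$\gamma_v\gg0$ has a deep representative $l'$. Put
\[
A_i(l')=H^0(\tX_i\setminus E^i,\cL(-l'))\,/\,H^0(\tX_i,\cL(-l')).
\]
By (\ref{eq:van}), $\cL(-l')$ has no $H^1$ on $\tX$ or on $\tX_i$. The
exact sequences of cohomology with supports in $\bigcup_iE^i$, together
with excision, give
\begin{equation}\label{eq:loc}
\cF(\gamma)/H^0(\tX,\cL(-l'))\simeq\bigoplus_iA_i(l').
\end{equation}
The same holds for $l'+E_v$.

Let $\fh(\gamma)=\sum_{j\ge1}\fp(\gamma-jE_v)$, the codimension of
$\cF(\gamma)$ in $H^0(\tX\setminus E,\cL(-l'))$. Combine (\ref{eq:g}) and
(\ref{eq:loc}), and apply (\ref{eq:orth}) to $K+2l'$. For $\gamma_v\gg0$
this yields
\[
\fh(\gamma)=\frac{(K_v+2\gamma_v)^2}{8m}-\frac18+\epsilon(\gamma),
\qquad
\epsilon(\gamma):=\fg(\cL(-l'))-\sum_i\fg(\cL_i(-R_il')).
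\]
The function $\epsilon$ factors through a finite quotient of $\Lambda$.
Since $\Lambda$ maps onto $H$ and onto each $H_i$, its mean is
$\bar\epsilon=\bar\fg(\cL)-\sum_i\bar\fg(\cL_i)$.

For suitable $N$, the group $\Lambda$ is a union of $N|H|$ progressions
with step $NE_v$ on each of which $\epsilon$ is constant. The polar part
at $s=0$ of $\sum_{j\ge0}(b+jN)^ke^{-s(b+jN)}$ is $k!/(Ns^{k+1})$.
Moreover $\sum_\gamma\fh(\gamma)t^{\gamma_v}=\cP_v(t)\,t/(1-t)$. Hence
\[
\frac{\cP_v(e^{-s})}{e^s-1}=\frac{|H|}{ms^3}
\Big(1+\frac{K_v}2\,s+\Big(\frac{K_v^2}8+m\bar\epsilon-\frac m8\Big)s^2
+O(s^3)\Big).
\]
Applying $\kappa$, we obtain
\begin{equation}\label{eq:an}
\bar\fg(\cL)-\sum_i\bar\fg(\cL_i)=\frac18+\frac{\kappa(\cP_v)-1/24}{m}.
\end{equation}

Let $m^i_{uw}$ be the numbers $m_{uw}$ of the graph $\Gamma_i$. Applying
(\ref{eq:orth}) to $E_v$ and to $E_u^*$, with $u\in\Gamma_i$, gives
\begin{equation}\label{eq:ms}
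m_{uv}=m\,m^i_{uw_i},\qquad
E_v^2+\sum_im^i_{w_iw_i}=-\frac1m,\qquad
m_{uu}=m^i_{uu}+\frac{m_{uv}^2}m .
\end{equation}
Also $24\,\kappa(Z_v)=\sum_u(\delta_u-2)m_{uv}^2$. Substituting these into
(\ref{eq:cw}), we find
\[
-\lambda(M)+\sum_i\lambda(M_i)=\frac18+\frac{\kappa(Z_v)-1/24}{m}.
\]
Subtracting this from (\ref{eq:an}) proves (\ref{eq:rec}). \qed

\section{Principal cycles of hypersurface singularities}

\subsection{}
In this section the exceptional curves may have any genus.

\begin{theorem}\label{th:root}
Let $(X,o)$ be a normal surface singularity whose resolution graph is a
tree. Assume that it is a hypersurface, or more generally that it admits
an injective holomorphic map to $(\C^3,0)$. Then some good resolution of
$(X,o)$ has a root.
\end{theorem}

\begin{corollary}\label{cor:deg}
Under these assumptions $\cO_{X,o}$ has an ideal, primary to the maximal
ideal, with a single Rees valuation, and the graded ring of this
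valuation is finitely generated. If the link is a rational homology
sphere, then $(X,o)$ has a flat degeneration to a weighted cone over a
rational curve with only unibranch singularities.
\end{corollary}

This follows from (\ref{pr:gen})(1). The degeneration is given by the
extended Rees algebra of the valuation.

\begin{example}\label{ex:noroot}
The map to $\C^3$ cannot be dropped. The minimal resolutions of the
singularities $E_{12}$ and $Z_{11}$ each contain one cuspidal cubic, say
$C_1$ and $C_2$, with $C_i^2=-i$. Choose smooth points $P_i\in C_i$ with
$\cO(-C_i)|_{C_i}\not\simeq\cO(iP_i)$, and plumb the two surfaces at
$P=P_1=P_2$. The curve $C_1\cup C_2$ contracts to a singularity with
integral homology sphere link.

Restrict the divisor of a nonzero function in the maximal ideal to $C_i$.
Since $\Pic(C_i)$ has no torsion, the strict transform of its zero curve
must meet $C_i\setminus P$, both for $i=1$ and for $i=2$. By
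(\ref{pr:gen})(1), no resolution has a root. In particular this
singularity has no injective map to $\C^3$.
\end{example}

\subsection{Preparations. The Jung model}\label{ss:jung}
Let $(x,y,z):(X,o)\to(\C^3,0)$ be injective. After a linear change of
coordinates, $(x,y):(X,o)\to(\C^2,0)$ is finite. Let $B\to\C^2$ be a
nontrivial composition of point blow-ups over $0$ after which the total
transform of the branch curve has normal crossings, and let $D\subset B$
be the exceptional curve. Let $X'$ be the normalized pullback of $X$,
with the finite map $p:X'\to B$, and put $E'=p^{-1}(D)$.

The surface $X'$ has only cyclic quotient singularities, and their
minimal resolution $\tX\to X'$ is a good resolution of $(X,o)$
\cite[III.5]{BPV}. Two components of $E'$ meet precisely at the points
lying over the double points of $D$. The graph of $\tX$ arises from the
dual graph $\Gamma'$ of $E'$ by subdividing edges and attaching strings.
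Hence $\Gamma'$ is a tree.

An edge of $\Gamma'$, that is, a double point $q_0$ of $E'$, divides $E'$
into two connected curves meeting only at $q_0$. We call them the
\emph{sides} of $q_0$. A side is \emph{principal} if a neighbourhood $U$
of it in $X'$ carries a holomorphic function with zero set $E'\cap U$.
The next lemma is proved in \S\ref{s:proof}.

\begin{lemma}\label{lem:key}
At least one of the two sides of each double point of $E'$ is principal.
\end{lemma}

\subsection{Proof of (\ref{th:root})}
If an edge of $\Gamma'$ has a side which is not principal, orient the
edge towards that side. By (\ref{lem:key}), no edge receives two
orientations. A tree has more vertices than edges, so some vertex $v$ has
no outgoing edge.

A branch of $v$ in $\tX$ is of one of two kinds. It may be the preimage
of the side, not containing $v$, of an edge at $v$; this side is
principal by the choice of $v$. Otherwise it is the string resolving a
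cyclic quotient singularity of $X'$ which lies on no other component of
$E'$. Such a string is principal, because every curve on a quotient
singularity is $\Q$-Cartier. Thus $v$ is a root. \qed

\section{The Casson--Walker bound}

\subsection{}
From now on in this section the link is a rational homology sphere.

\begin{theorem}\label{th:main}
Let $(X,o)\subset(\C^3,0)$ be a normal surface singularity whose link $M$
is a rational homology sphere. Then for every line bundle $\cL$ on every
good resolution,
\begin{equation}\label{eq:main}
\sum_{h\in H}\fg(\cL(-r_h))\ \le\ -|H|\,\lambda(M)
=-\sum_{\sigma\in\mathrm{Spin}^c(M)}\sw_\sigma .
\end{equation}
The same holds if $(X,o)$ only admits an injective holomorphic map to
$(\C^3,0)$.
\end{theorem}

Taking $\cL$ trivial and using (\ref{eq:uac}), we get:

\begin{corollary}\label{cor:uac}
The universal abelian cover of such a singularity satisfies
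\[
p_g(Y,o)\ \le\ -|H|\,\lambda(M)-\sum_{h\in H}\frac{(K+2r_h)^2+|\cV|}8 .
\]
\end{corollary}

By \cite{BN,N}, the right hand side equals $p_g(Y,o)$ for every
splice-quotient. So the bound is sharp. If the link of a hypersurface
also supports a splice-quotient, then the geometric genus of the
universal abelian cover of the hypersurface is at most that of the
splice-quotient.

For $H=0$ there is only one spin$^c$ structure, and (\ref{eq:main}) is
(\ref{eq:conj}) itself. By Durfee's formula \cite{Du}, the signature of
the Milnor fibre is $-8\fg(\cO)$, so it is then at least $8\lambda(M)$.
The opposite inequality, also predicted in \cite{NW}, is not treated
here.

\begin{example}
Consider the superisolated singularity of the plane quintic with cusps of
types $(3,4)$ and $(2,7)$. By \cite[\S4.1]{LMN} it has $|H|=5$,
$-|H|\lambda(M)=21/2$, $\fg(\cO)=9/2$ and
$-\sw_{\sigma_{\mathrm{can}}}=5/2$. Thus the trivial bundle violates
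(\ref{eq:conj}) by $2$. By (\ref{eq:main}), the values of $\fg$ on the
other four natural classes add up to at most $6$, although their
Seiberg--Witten bounds add up to $8$.
\end{example}

Theorem (\ref{th:main}) follows from (\ref{th:root}) and the next
comparison of the series of (\ref{ss:cdg}).

\begin{proposition}\label{pr:kappa}
If $v$ is a root and $c_1(\cL)=0$, then $\kappa(\cP_v)\le\kappa(Z_v)$.
\end{proposition}

Indeed, $\bar\fg(\cL)$ is unchanged by blow-ups and by twisting with
natural line bundles. A root remains a root after a blow-up, as one sees
by pulling back the functions in (\ref{def:root}); a new branch over a
smooth point of $E$ on $E_v$ is clearly principal. So by (\ref{th:root})
we may assume that $\tX$ has a root and that $c_1(\cL)=0$. Then
(\ref{eq:rec}), (\ref{pr:gen})(2) and (\ref{pr:kappa}) give
$\bar\fg(\cL)+\lambda(M)\le0$ by induction on $|\cV|$.

\subsection{Preparations. Linear conditions on the projective line}
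Let $W$ be a vector space of germs of meromorphic sections of a line
bundle at a point of a smooth curve. Call $W$ \emph{bounded} if, for some
$N$, it contains all germs of order $\ge N$ and no germ of order $<-N$.
If $S\subset\Z$ is the set of orders of its nonzero elements, put
\begin{gather*}
\ind W=|S\cap\Z_{<0}|-|\Z_{\ge0}\setminus S|,\\
\wt W=|\{(c,b):c\in S,\ b\in\Z\setminus S,\ c<b\}| .
\end{gather*}
The Laurent polynomial $\sum_{c\in S}t^c-\sum_{c\ge-\ind W}t^c$ vanishes
at $t=1$, and its derivative there is $-\wt W$. Therefore
\begin{equation}\label{eq:S}
(1-t)\sum_{c\in S}t^c=t^{-\ind W}+\wt W\cdot(1-t)^2+O((1-t)^3).
\end{equation}

\begin{lemma}\label{lem:line}
Let $\cN$ be a line bundle on $\PP^1$. At finitely many distinct points
$P_i$, fix bounded spaces $W_i$ of germs of sections of $\cN$ and local
frames $\sigma_i$ of $\cO(1)$. For $k\in\Z$, let $V_k$ be the space of
meromorphic sections of $\cN(k)$ which are holomorphic away from the
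$P_i$ and whose germ at $P_i$ lies in $\sigma_i^kW_i$. Put
$\chi=\deg\cN+1+\sum_i\ind W_i$. Then
\[
\sum_{k\in\Z}\big(\dim V_k-\max\{\chi+k,0\}\big)\ \le\ \sum_i\wt W_i .
\]
\end{lemma}

The terms are non-negative by Riemann--Roch. The determinant in the proof
is a tau function on Wilson's adelic Grassmannian, and the computation of
its leading term is of a kind familiar from that theory \cite{Wil}.

\begin{proof}
Twisting $\cN$ by $\sum_i(\ind W_i)P_i$ and shifting $k$, we may assume
that all $\ind W_i=0$ and that $\cN=\cO(-1)$. Then $\chi=0$.

Each $\sigma_i$ agrees to first order at $P_i$ with a unique global
section of $\cO(1)$. Choose a point $\infty$ different from the $P_i$ and
from the zeros of these sections. Let $z$ be a coordinate on its
complement, and put $z_i=z-z(P_i)$. Trivialize $\cO(1)$ by the section
vanishing at $\infty$. Up to a constant, $\sigma_i$ becomes a unit
$u_i=1+\alpha_iz_i+\cdots$ with $\alpha_i\ne0$. The elements of $V_k$
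become rational functions of order at least $1-k$ at $\infty$.

Take $N$ large, let $R$ be the span of the functions $z_i^{-a}$ with
$1\le a\le N$, and consider
\[
\Theta_k:R\longrightarrow\bigoplus_iz_i^{-N}\C\{z_i\}/W_i,
\qquad f\longmapsto(u_i^{-k}f)_i .
\]
For $k\le0$ the kernel contains $V_k$. For $k\ge0$ it is cut out of $V_k$
by $k$ linear conditions. In both cases
\begin{equation}\label{eq:ker}
\dim\ker\Theta_k\ge\dim V_k-\max\{k,0\}.
\end{equation}

Let $S_j$ be the set of orders of $W_j$, and $B_j=\Z_{\ge-N}\setminus S_j$.
This set has $N$ elements, and the $z_j^b$ with $b\in B_j$ form a basis
of the $j$-th summand. If $c\in S_j$, the class of $z_j^c$ is a
combination of basis elements with $b>c$. Hence the entry of $\Theta_k$ in
row $(j,b)$ and column $(i,a)$ is a polynomial in $k$ of degree at most
$a+b$. Its coefficient of $k^{a+b}$ is $0$ if $i\ne j$, and
$(-\alpha_j)^{a+b}/(a+b)!$ if $i=j$. Here $1/n!=0$ for $n<0$.

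Counting the elements of $S_j$ below each $b$ gives
$\sum_{b\in B_j}b+\sum_{a=1}^Na=\wt W_j$. So $\det\Theta_k$ has degree at
most $\sum_j\wt W_j$, and its coefficient in that degree is
\[
\prod_j(-\alpha_j)^{\wt W_j}\,
\det\Big(\frac1{(a+b)!}\Big)_{b\in B_j,\ 1\le a\le N}.
\]
Now $(b+N)!/(a+b)!$ is a monic polynomial in $b$ of degree $N-a$. Thus
each of the last determinants is a nonzero multiple of a Vandermonde
determinant. Consequently $\det\Theta_k$ is a nonzero polynomial of degree
$\sum_j\wt W_j$. It vanishes at $k$ to order at least $\dim\ker\Theta_k$,
and (\ref{eq:ker}) finishes the proof.
\end{proof}

\subsection{Proof of (\ref{pr:kappa})}
We use induction on $|\cV|$ and the notations of (\ref{ss:gen}). For a
single vertex, $\cP_v=Z_v=(1-t^m)^{-2}$.

For $l'\in L_i'$, let $W_i(l')$ be the space of germs at $P_i$ obtained by
restricting to $C_i$ the sections of $\cL_i(-l')$ on
$\tX_i\setminus E^i$. If $l'$ is deep with respect to $w_i$, then
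$H^1(\cL_i(-l')(-C_i))=0$ by (\ref{pr:gen})(3) and (\ref{eq:van}). In that
case
\begin{equation}\label{eq:onto}
H^0(\tX_i,\cL_i(-l'))\longrightarrow H^0(C_i,\cL_i(-l'))
\quad\text{is onto.}
\end{equation}
Together with (\ref{eq:low}), this shows that $W_i(l')$ is bounded for
every $l'$. If $S_i(l')$ is its set of orders, then $l'_{w_i}+S_i(l')$
depends only on the class $\tau=[l']\in H_i$. So we may define
\begin{gather*}
x_i(\tau)=l'_{w_i}-\ind W_i(l'),\qquad n_i(\tau)=\wt W_i(l'),\\
\cQ_i(t)=\sum_{\tau\in H_i}\ \sum_{c\in S_i(l')}t^{\,l'_{w_i}+c}.
\end{gather*}
Means, denoted by a bar, and variances refer to the uniform measure on a
finite group. With $t=e^{-s}$, formula (\ref{eq:S}) gives
$(1-t)\cQ_i=\sum_\tau\big(e^{-sx_i(\tau)}+n_i(\tau)s^2\big)+O(s^3)$. Hence
\begin{equation}\label{eq:kQ}
\kappa((1-t)\cQ_i)=\tfrac12\Var(x_i)+\bar n_i .
\end{equation}

\smallskip\noindent\emph{Step 1.} We show that
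\begin{equation}\label{eq:step1}
\kappa\big((1-t^m)^2\cP_v\big)\le m^2\sum_i\kappa\big((1-t)\cQ_i\big).
\end{equation}
Let $l'\in L'$ represent $\gamma\in\Lambda$, and put $\tau_i=[R_il']$.
Apply (\ref{lem:line}) on $E_v$, with $\cN=\cL(-l')|_{E_v}$ and
$W_i=W_i(R_il')$. We have $\cO(-E_v^*)|_{E_v}=\cO(1)$, and for $\sigma_i$
we take the restriction of a trivialization of $\cO(-E_v^*)$ on $\tX_i$.
Such a trivialization exists because $v$ is a root. Restriction to $E_v$
then embeds $\cF(\gamma+kE_v^*)/\cF(\gamma+kE_v^*+E_v)$ in $V_k$, for
every $k$. Intersecting (\ref{eq:orth}) with $E_v$, we see that the
number $\chi$ of the lemma is
\[
\chi(\gamma)=\frac{\gamma_v}m+1-\sum_ix_i(\tau_i).
\]

If $\gamma_v\gg0$, then $\fp(\gamma)=\chi(\gamma)$. To see this, take $l'$
deep. By (\ref{eq:van}), the quotient
$H^0(\tX,\cL(-l'))/H^0(\tX,\cL(-l'-E_v))$ has dimension $\deg\cN+1$. Also
by (\ref{eq:van}), the restriction from $\tX_i$ to $C_i$ is onto on
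holomorphic sections of $\cL(-l')$. Hence there is an exact sequence
\[
0\to A_i(l'+E_v)\to A_i(l')\to W_i/H^0(C_i,\cL(-l'))\to0,
\]
whose last term has dimension $\ind W_i$. Now apply (\ref{eq:loc}) to $l'$
and to $l'+E_v$.

By (\ref{eq:T}), the cosets of $\Z E_v^*$ in $\Lambda$ are indexed by
$\tau=(\tau_i)\in\prod_iH_i$. Each coset has exactly one element $\gamma$
with $\chi(\gamma)=0$, and this element has
$\gamma_v=m\big(\sum_ix_i(\tau_i)-1\big)$. The coset therefore contributes
\[
\frac{t^{\,m\sum_ix_i(\tau_i)}}{(1-t^m)^2}+e_\tau(t)
\]
to $\cP_v$, where $e_\tau$ is a finite sum of monomials. By
(\ref{lem:line}), $e_\tau(1)\le\sum_in_i(\tau_i)$. Summing over $\tau$ we
get
\[
\kappa\big((1-t^m)^2\cP_v\big)\le
m^2\Big(\tfrac12\Var\Big(\sum_ix_i\Big)+\sum_i\bar n_i\Big).
\]
The $x_i$ are independent on $\prod_iH_i$, so their variances add. This is
where the summation over all spin$^c$ structures is needed. Now
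(\ref{eq:kQ}) gives (\ref{eq:step1}).

\smallskip\noindent\emph{Step 2.} Let $\cP^i$ and $Z^i$ be the series of
(\ref{ss:cdg}) for $(\tX_i,w_i,\cL_i)$, and put $m_i=m^i_{w_iw_i}$. We show
that
\begin{equation}\label{eq:step2}
\kappa(\cQ_i)\le\kappa\big((1-t^{m_i})\cP^i\big).
\end{equation}
For $\tau=[l']\in H_i$, filter $N_\tau=H^0(\tX_i\setminus E^i,\cL_i(-l'))$
by the value $l'_{w_i}+\ord_{E_{w_i}}$. The sum of the Poincar\'e series
of these filtrations is $\cP^i$. Let $\zeta$ be the section of
$\cO(-E_{w_i}^*)$ with divisor $C_i$. The kernel of $N_\tau\to W_i(l')$ is
$\zeta N_{\tau-[E^*_{w_i}]}$, and multiplication by $\zeta$ raises values
by exactly $m_i$. So the image filtrations $F^y$ on the spaces $W_i(l')$
have total Poincar\'e series $(1-t^{m_i})\cP^i$.

The same spaces are filtered by $l'_{w_i}+\ord_{P_i}$. These filtrations
$\hat F^y$ have total series $\cQ_i$. Clearly $F^y\subset\hat F^y$.
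Equality holds for $y\ll0$, when both are the whole space. It also holds
for $y\gg0$, by (\ref{eq:onto}) applied to a deep representative with
$l'_{w_i}=y$. Thus $d(t)=\sum_{\tau,y}\dim(\hat F^y/F^y)\,t^y$ is a finite
sum, and
\[
(1-t)(1-t^{m_i})\cP^i=(1-t)\cQ_i+t^{-1}(1-t)^2\,d(t).
\]
The first term on the right has the value $|H_i|$ at $t=1$. So the second
term raises $\kappa$ by $d(1)/|H_i|\ge0$, which proves (\ref{eq:step2}).

\smallskip\noindent\emph{Step 3.} By (\ref{pr:gen})(2) and induction,
$\kappa(\cP^i)\le\kappa(Z^i)$. The first identity of (\ref{eq:ms}) gives
\[
(1-t^m)^2Z_v(t)=\prod_i(1-t^m)(1-t^{mm_i})\,Z^i(t^m).
\]
Together with (\ref{eq:kappa}), (\ref{eq:step1}) and (\ref{eq:step2}), this
yields
\[
\kappa\big((1-t^m)^2\cP_v\big)
\le m^2\sum_i\kappa\big((1-t)(1-t^{m_i})Z^i\big)
=\kappa\big((1-t^m)^2Z_v\big).
\]
This proves (\ref{pr:kappa}). \qed

\section{The proof of (\ref{lem:key})}\label{s:proof}

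We keep the notations of (\ref{ss:jung}) and fix a double point $q_0$ of
$E'$. We shall multiply together factors $z-z_a$, where the $z_a$ are the
values of $z$ on one side of $q_0$. By injectivity, such a product has no
non-exceptional zeros near the other side. The difficulty is that the
number of factors jumps at $p(q_0)$.

\subsection{Pieces and sheets}
The point $q=p(q_0)$ divides $D$ into two connected curves $D'$ and $D''$.
Choose small neighbourhoods $U'$ and $U''$ of them which intersect in a
bidisc around $q$. We use coordinates $(\xi,\eta)$ there, with
$D'=\{\xi=0\}$ and $D''=\{\eta=0\}$.

Write $p^{-1}(q)=\{q_0,\dots,q_r\}$. The connected components of
$p^{-1}(D')$ and of $p^{-1}(D'')$ will be called \emph{pieces}. Each $q_j$
lies on one piece $\Pi'_j$ over $D'$ and on one piece $\Pi''_j$ over $D''$.
With the $q_j$ as edges, the pieces form a tree. Each side of $q_0$ is a
union of pieces.

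Suppose that $r=0$. Then one side lies entirely over $D''$. Take a curve
germ in $\C^2$ whose strict transform avoids $D''$. The pullback of its
equation shows that this side is principal. From now on let $r\ge1$.

Near $q$, the map $p$ is unramified outside $\xi\eta=0$. Its local
sections become single valued in the variables $\xi^{1/N},\eta^{1/N}$, for
some $N$. We call them \emph{sheets}. Each sheet passes through one $q_j$.
The group $\Xi=\mu_N\times\mu_N$ permutes transitively the sheets through
$q_j$; let $e_j$ be their number. The pullback of a function or form
$\varphi$ by the sheet $a$ is written $\varphi_a$.

Since $(x,y,z)$ is injective, $z_a-z_b$ has no zeros outside $\xi\eta=0$
when $a\ne b$. It is therefore a non-constant monomial times a unit. For
fixed $a$, these monomials are totally ordered by divisibility, because
$(z_a-z_b)-(z_a-z_c)$ is again a monomial times a unit.

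Fix an irrational number $\varepsilon>0$. Let $\nu$ be the monomial
valuation on the ring $\C\{\xi^{1/N},\eta^{1/N}\}[1/\xi\eta]$ with
$\nu(\xi)=1$ and $\nu(\eta)=\varepsilon$. Distinct monomials have distinct
values. We say that a finite family of elements of this ring is
\emph{defined over $U'$} if its elementary symmetric functions extend to
meromorphic functions on $U'$ which are holomorphic outside $D$. The same
term is used for $U''$.

\begin{lemma}\label{lem:max}
If a family defined over $U'$ and a family defined over $U''$ have the same
minimal valuation $\mu<\infty$, then $\mu\ge0$.
\end{lemma}

\begin{proof}
If exactly $k$ members of a family have the valuation $\mu$, then its
$k$-th elementary symmetric function has the valuation $k\mu$. Taking
powers, we get meromorphic functions $\varphi'$ on $U'$ and $\varphi''$ on
$U''$, holomorphic outside $D$, with $\nu(\varphi')=\nu(\varphi'')=n\mu$
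for some $n>0$.

Blow up the centre of $\nu$ repeatedly, until both functions are a
monomial times a unit there. This centre is a double point of the
exceptional curve, and the two monomials coincide. Let $l$ be the cycle
given by the multiplicities of $\varphi'$ on one side of this point and by
those of $\varphi''$ on the other. Near each exceptional component, $l$ is
the exceptional part of the divisor of $\varphi'$ or of $\varphi''$, and
the remaining part of that divisor is effective. So $l$ is anti-nef, hence
effective. Thus $\mu\ge0$.
\end{proof}

\subsection{The nearest sheets}\label{ss:near}
For $j\ne k$, let $\rho(j,k)>0$ be the maximum of $\nu(z_a-z_b)$ over the
sheets $a$ through $q_j$ and $b$ through $q_k$. Using $\Xi$, one may
prescribe $a$. Hence, for distinct indices,
\begin{equation}\label{eq:ultra}
\rho(j,k)\ge\min\{\rho(i,j),\rho(i,k)\}.
\end{equation}

\begin{lemma}\label{lem:desc}
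Suppose that $q_j$ and $q_k$ do not lie on a common piece. Then there are
$\tilde\jmath\ne\tilde k$ with $\rho(\tilde\jmath,\tilde k)>\rho(j,k)$ such
that
\[
(\Pi'_{\tilde\jmath},\Pi'_{\tilde k})=(\Pi'_j,\Pi'_k)
\quad\text{or}\quad
(\Pi''_{\tilde\jmath},\Pi''_{\tilde k})=(\Pi''_j,\Pi''_k).
\]
\end{lemma}

\begin{proof}
Let $a$ and $b$ run over the sheets through the points of $\Pi'_j$ and of
$\Pi'_k$ respectively. The symmetric functions of the differences
$z_a-z_b$ are holomorphic on $U'$. By injectivity, their product has no
zeros outside $D$. So the family $\{1/(z_a-z_b)\}$ is defined over $U'$.
In the same way $\Pi''_j$ and $\Pi''_k$ give a family defined over $U''$.
If the lemma were false, both families would have the minimal valuation
$-\rho(j,k)<0$. This contradicts (\ref{lem:max}).
\end{proof}

Put
\[
\rho=\max_{j\ne0}\rho(0,j),\qquad \cC=\{0\}\cup\{j\ne0:\rho(0,j)=\rho\}.
\]
By the total ordering noted above, $\cC$ does not depend on $\varepsilon$.
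We draw two consequences from (\ref{lem:desc}).

\smallskip
(a) \emph{If $j,k\ne0$ and $\rho(j,k)\ge\rho$, then $q_j$ and $q_k$ lie on
the same side of $q_0$.}

Use descending induction on $\rho(j,k)$. The claim is clear if the two
points lie on a common piece. Otherwise take $\tilde\jmath,\tilde k$ from
(\ref{lem:desc}). Neither is $0$, as $\rho(\tilde\jmath,\tilde k)>\rho$. By
induction the corresponding points lie on the same side, and so do $q_j$
and $q_k$.

By (a) and (\ref{eq:ultra}), all $q_j$ with $j\in\cC\setminus\{0\}$ lie on
one side. Call this side $\Sigma_1$ and the other $\Sigma_2$. We will show
that \emph{$\Sigma_2$ is principal}. After exchanging $D'$ and $D''$ if
necessary, we have $\Pi'_0\subset\Sigma_1$ and $\Pi''_0\subset\Sigma_2$.

Let $I_0$ be the set of sheets through $q_0$. For $i=1,2$, let $I_i$ be
the set of sheets through the points of $\Sigma_i\setminus\{q_0\}$. By (a)
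and the definition of $\cC$,
\begin{equation}\label{eq:far}
\nu(z_a-z_b)<\rho\qquad(a\in I_0\cup I_1,\ b\in I_2).
\end{equation}

Choose an index in $\cC\setminus\{0\}$, say $1$, such that no other edge
from $\cC$ lies between $q_0$ and $q_1$ in the tree of pieces. The point
$q_1$ divides $\Sigma_1$ into a \emph{near} part, which contains $q_0$, and
a \emph{far} part.

\smallskip
(b) \emph{The piece $\Pi'_1$ is near and the piece $\Pi''_1$ is far.}

Since the pieces form a tree, we can give them integer heights so that
\[
\operatorname{ht}(\Pi''_j)-\operatorname{ht}(\Pi'_j)=
\begin{cases}1&\text{if }j\in\cC,\\0&\text{otherwise.}\end{cases}
\]
If $\rho(j,k)\ge\rho$, then by (\ref{eq:ultra}) both or neither of $j,k$
lie in $\cC$. For such pairs the two equalities
$\operatorname{ht}(\Pi'_j)=\operatorname{ht}(\Pi'_k)$ and
$\operatorname{ht}(\Pi''_j)=\operatorname{ht}(\Pi''_k)$ are therefore
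equivalent. They hold if $q_j$ and $q_k$ lie on a common piece. By
(\ref{lem:desc}) and descending induction, they hold for all such pairs.
In particular $\operatorname{ht}(\Pi'_1)=\operatorname{ht}(\Pi'_0)$. By the
choice of $q_1$, the near piece through $q_1$ also has the height of
$\Pi'_0$. So it is $\Pi'_1$.

\subsection{The function}
Choose sheets through $q_0$ and through $q_1$ whose values of $z$, denoted
by $z_0$ and $z_1$, satisfy $\nu(z_1-z_0)=\rho$. This choice too is
independent of $\varepsilon$.

For a piece $\Pi$, let $F_\Pi(T)=\prod_a(T-z_a)$, where $a$ runs over the
sheets through the points of $\Pi$. Its coefficients are holomorphic on
$U'$ or on $U''$, according as $\Pi$ lies over $D'$ or over $D''$. Give
the pieces of $\Sigma_1$ the positive integer weights
\[
c_\Pi=\frac{N^2}{e_0}\ \ \text{for near }\Pi,\qquad
c_\Pi=\frac{N^2}{e_0}+\frac{N^2}{e_1}\ \ \text{for far }\Pi .
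\]
Let $G'$ and $G''$ be the products of the $F_\Pi^{c_\Pi}$ over the pieces
of $\Sigma_1$ lying over $D'$ and over $D''$ respectively. Both have
positive degree. In the quotient $G''/G'$, the factors belonging to $q_j$
cancel for $j\ne0,1$. By (b), what remains is
\begin{equation}\label{eq:ratio}
\frac{G''(T)}{G'(T)}=\prod_{\tau\in\Xi}\frac{T-\tau z_1}{T-\tau z_0}.
\end{equation}

Let $V'$ and $V''$ be the unions of those components of $p^{-1}(U')$ and of
$p^{-1}(U'')$ which contain pieces of $\Sigma_2$. Their union is a
neighbourhood of $\Sigma_2$. Their intersection consists of neighbourhoods
of the points $q_k\in\Sigma_2\setminus\{q_0\}$. By injectivity, the
functions $G'(z)$ on $V'$ and $G''(z)$ on $V''$ vanish exactly on $E'$.

For $b\in I_2$, (\ref{eq:far}) and the total ordering show that
$(\tau z_1-\tau z_0)/(z_b-\tau z_0)$ is holomorphic and vanishes at the
origin. So on $V'\cap V''$ we have $G''(z)/G'(z)=e^g$, where $g$ is
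holomorphic and
\begin{equation}\label{eq:gb}
g_b=\sum_{\tau\in\Xi}\log\Big(1+\frac{\tau z_1-\tau z_0}{\tau z_0-z_b}\Big)
\qquad(b\in I_2).
\end{equation}

Let $\widetilde\Sigma$ be the preimage of $\Sigma_2$ in $\tX$, and let $V$
be a small strictly pseudoconvex neighbourhood of it. By Mayer--Vietoris,
$g$ defines a class $[g]\in H^1(V,\cO)$. Suppose that $[g]=0$. Then, after
shrinking, $g=g'-g''$ with $g'$ holomorphic on $V'$ and $g''$ holomorphic
on $V''$. The functions $G'(z)e^{g'}$ and $G''(z)e^{g''}$ glue, and
$\Sigma_2$ is principal. It remains to prove that $[g]=0$.

\subsection{The vanishing of the obstruction}
By Laufer's duality \cite[(3.4)]{Laufer}, $H^1(V,\cO)$ is dual to
$H^0(V\setminus\widetilde\Sigma,\Omega^2)/H^0(V,\Omega^2)$. A Dolbeault
representative $\alpha$ pairs with a $2$-form $\omega$ by integration of
$\alpha\wedge\omega$ over the link of $\widetilde\Sigma$.

We represent $[g]$ by $g\,\bar\partial(\psi\circ p)$ on $V'\cap V''$,
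extended by zero, where $\{\psi,1-\psi\}$ is a partition of unity for
$\{U',U''\}$. By Stokes' theorem, the pairing is the sum of the integrals
of $g\omega$ over tori around the points $q_k\in\Sigma_2\setminus\{q_0\}$.
All these tori are oriented as preimages of one torus around $q$. So we
must show, for each holomorphic $2$-form $\omega$ on
$V\setminus\widetilde\Sigma$, that
\begin{equation}\label{eq:goal}
\text{the coefficient of }\frac{d\xi\wedge d\eta}{\xi\eta}\text{ in }
\sum_{b\in I_2}g_b\,\omega_b\text{ is zero.}
\end{equation}

Fix $\omega$, which is meromorphic along $\widetilde\Sigma$, and write
$\omega=\varphi\,dx\wedge dy$. Near $q$ we have
$dx\wedge dy=J\,d\xi\wedge d\eta/\xi\eta$, where $J$ is a non-constant
monomial times a unit. Put $A=\nu(J)>0$. The component of $\Sigma_1$
through $q_0$ lies over $\xi=0$, and $\omega$ has no pole along it. Hence,
for $b\in I_0$, the series $\varphi_bJ$ is divisible by $\xi^{1/N}$, and
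its exponents of $\eta$ are bounded below. We now take $\varepsilon$ so
small that
\begin{equation}\label{eq:small}
\nu(\varphi_b)>-A\qquad(b\in I_0).
\end{equation}

Consider the rational functions
\[
f(T)=\sum_{b\in I_2}\frac{\varphi_b}{T-z_b},\qquad
f^*(T)=\sum_{b\in I_0\cup I_2}\frac{\varphi_b}{T-z_b},
\]
and write $f_n=f^{(n)}/n!$ and $f_n^*=f^{*(n)}/n!$ for their divided
derivatives in $T$. Over $U'$, the sheets of the pieces of $\Sigma_1$ and
of $\Sigma_2$ form the sets $I_0\cup I_1$ and $I_2$. Over $U''$ they form
the sets $I_1$ and $I_0\cup I_2$.

The trace of a holomorphic $2$-form under a finite map of smooth surfaces
is holomorphic. So the polynomial $f(T)\prod_{b\in I_2}(T-z_b)$ has
coefficients which are meromorphic on $U'$ and holomorphic outside $D$. By
injectivity, $f_n(z)$ is then meromorphic near the pieces of $\Sigma_1$
over $D'$, with poles only on $E'$. The same argument applies to $f^*$
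over $U''$. Thus
\begin{equation}\label{eq:fam}
\begin{aligned}
&\{f_n(z_a)\}_{a\in I_0\cup I_1}&&\text{is defined over }U',\\
&\{f_n^*(z_a)\}_{a\in I_1}&&\text{is defined over }U''.
\end{aligned}
\end{equation}

Expanding the logarithms in (\ref{eq:gb}) gives
\[
\sum_{b\in I_2}g_b\varphi_b=\sum_{\tau\in\Xi}\ \sum_{n\ge0}
\frac{f_n(\tau z_0)\,(\tau z_1-\tau z_0)^{n+1}}{n+1}.
\]
Put $\mu(a,n)=\nu(f_n(z_a))+(n+1)\rho$. We claim that
\begin{equation}\label{eq:claim}
\mu(a,n)>-A\qquad(a\in I_0\cup I_1,\ n\ge0).
\end{equation}
Granting this, $J\sum_bg_b\varphi_b$ has positive valuation. It therefore
has no constant term, which is (\ref{eq:goal}).

By (\ref{eq:far}), $\mu(a,n)\to\infty$ as $n\to\infty$. Suppose that the
minimum $\mu$ of these numbers satisfies $\mu\le-A$. Let $n$ be the largest
index for which it is attained.

For this $n$, the minimum is attained at some $a\in I_1$. Indeed, suppose
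that it is attained in $I_0$. Since $f$ is $\Xi$-invariant, it is then
attained at the sheet of $z_0$. By (\ref{eq:far}) we have the convergent
expansion
\[
f_n(z_1)=\sum_{i\ge0}\binom{n+i}{n}f_{n+i}(z_0)\,(z_1-z_0)^i .
\]
By the maximality of $n$, the terms with $i>0$ have larger valuation than
the first one. So the minimum is attained at the sheet of $z_1$ too.

For $a\in I_1$ and $b\in I_0$ we have $\nu(z_a-z_b)\le\rho$. With
(\ref{eq:small}), this gives
\[
\nu\big(f_n^*(z_a)-f_n(z_a)\big)+(n+1)\rho
\ \ge\ \min_{b\in I_0}\nu(\varphi_b)\ >\ -A\ \ge\ \mu .
\]
Consequently both families in (\ref{eq:fam}) have the minimal valuation
$\mu-(n+1)\rho$. This number is negative, which contradicts
(\ref{lem:max}). Hence (\ref{eq:claim}) holds, $[g]=0$, and $\Sigma_2$ is
principal. \qed

\end{document}
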